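\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rk}{Remark}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\n{\mathfrak n}
\newcommand\z{\mathfrak z}
\newcommand\B{\mathcal B}
\newcommand\N{\mathcal N}
\newcommand\p{\partial}
\newcommand\op[1]{\operatorname{#1}}

\begin{document}

\title[Rank 2 distributions and the method of Darboux]{Rank 2 distributions and the method of Darboux:\\ {\em bounds, valuations, algorithms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Darboux integrability of an equation $u_{xy}=F(x,y,u,u_x,u_y)$ with algebraic $F$ is decidable: the orders of its integrals admit a bound computable from $F$. The proof combines the geometry of highly symmetric rank 2 distributions with quantifier elimination for valued differential fields. The same method decides whether finitely many algebraic vector fields generate a finite-dimensional Lie algebra, and whether a polynomial derivation is locally nilpotent.
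\end{abstract}

\maketitle

\section*{Introduction and main results}

In 1870 G.\,Darboux \cite{D} proposed to solve a hyperbolic equation
\begin{equation}\label{E}
u_{xy}=F(x,y,u,u_x,u_y)
\end{equation}
by adjoining to it ordinary differential equations along the characteristics. Put $p_j=\p_x^ju$, $q_j=\p_y^ju$, and let $D_x,D_y$ be the total derivatives on \eqref{E}. The method applies when there are local analytic functions
$$
I(x,y,u,p_1,\dots,p_r),\qquad J(x,y,u,q_1,\dots,q_{r'})
$$
with $D_yI=0$, $D_xJ=0$, $I_{p_r}\ne0$ and $J_{q_{r'}}\ne0$. They are called \emph{integrals} of orders $r,r'\ge1$, and the equation is then \emph{Darboux integrable}.

For prescribed orders, the existence of integrals is settled by a finite computation. If the computation fails one tries higher orders, and the method does not say when to stop. The modern criterion, that the sequence of Laplace invariants terminates in both directions \cite{SZ,AKa,JA}, has the same defect. Lists of integrable equations go back to Goursat \cite{G} and Vessiot \cite{V}. They were much extended by Zhiber and Sokolov \cite{ZS} and are still growing \cite{Ka,St}. They contain arbitrary functions and series of unbounded order, so they do not supply a test either.

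By Anderson, Fels and Vassiliou \cite{AFV}, a Darboux integrable equation is the quotient of a product of two rank 2 distributions by a common symmetry group, the Vessiot group. Anderson and Kruglikov \cite[\S6.2]{AK} used their symmetry bounds for Monge equations to restrict the pairs of factors. Day and Zelenko \cite{DZ} have since extended the symmetry bound to all non-Goursat rank 2 distributions. These results compare the group with the factors, but bound neither of them in terms of $F$. No bound can depend on the degree of $F$ alone: the equation $u_{xy}=2n\sqrt{u_xu_y}/(x+y)$ has a Vessiot group of dimension $2n+1$ \cite{AK}.

Our main result gives a rule for stopping. Throughout, algebraic functions and varieties are given by polynomials over an explicit finitely generated field $k_0\subset\C$, for instance a number field.

\begin{theorem}\label{T1}
There is an algorithm which computes from an algebraic function $F$ an integer $b(F)$ with the following property: if \eqref{E} is Darboux integrable, then it has integrals $I,J$ of orders at most $b(F)$. In particular, Darboux integrability of \eqref{E} is decidable.
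\end{theorem}

An equally old question concerns ordinary equations. By Lie's theorem \cite{LS}, the systems $\dot w=\sum a_i(t)X_i(w)$ with arbitrary $a_i$ admit a common superposition rule exactly when the $X_i$ generate a finite-dimensional Lie algebra. Here too the obvious test, computing brackets, stops only when the answer is positive.

\begin{theorem}\label{T2}
There is an algorithm which decides whether finitely many rational vector fields on an irreducible algebraic variety generate a finite-dimensional Lie algebra.
\end{theorem}

\begin{cor}\label{C1}
It is decidable whether a derivation of $k_0[w_1,\dots,w_n]$ is locally finite, and whether it is locally nilpotent.
\end{cor}

This is the recognition problem of van den Essen, who solved it for $n=2$ \cite{E1}, \cite[\S1.4]{E2}. We know of no earlier solution for general $n$.

These results rest on one statement of differential algebra. Let $k$ be a differential field which is either finitely generated over $\Q$, or obtained from $k_0$ by adjoining finitely many differential indeterminates. Let $K\supset k$ be an explicitly given differential field, finitely generated over $k$ as a field. For $s\in K$ put
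\begin{equation}\label{sj}
s_0=1,\qquad s_{j+1}=s_j'+s\,s_j,\qquad U=\op{span}_k\{s_0,s_1,\dots\}.
\end{equation}
If $f\ne0$ and $f'=sf$, then $f^{(j)}=s_jf$. So $\dim U<\infty$ means that $f$ satisfies a linear differential equation over $k$.

\begin{theorem}\label{T3}
One can compute an integer $n_0\geq1$ such that, if $\dim U<\infty$, then
$$
\min_{j\ge0}\nu(s_j)=\min_{j<n_0}\nu(s_j)
$$
for every discrete valuation $\nu$ of $K$ that is trivial on $k$. Consequently it is decidable whether $\dim U<\infty$.
\end{theorem}

We prove Theorem \ref{T3} in Section \ref{S1}, using Scanlon's quantifier elimination \cite{Sc}, and deduce Theorem \ref{T2} in Section \ref{S2}. In Section \ref{S3} we show that a large Vessiot algebra has an abelian subquotient of almost the same dimension. In Section \ref{S4} we recover a Wronskian attached to this subquotient from boundedly many derivatives of $F$, and apply Theorem \ref{T3} to it.

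In Section \ref{S5} we show that Theorem \ref{T1} cannot be extended to families: it is undecidable whether an algebraic family of equations \eqref{E} has a Darboux integrable member.

\begin{rk}
We make no claim about complexity. The proof of Theorem \ref{T1} uses the characteristic coordinates $x,y$. It does not cover fully nonlinear equations or systems.
\end{rk}

\section{Valuations and linear differential equations}\label{S1}

Consider a field with a derivation $\delta$ and a valuation $\op{val}$ whose residue field has characteristic zero. We call it \emph{contractive} if $\op{val}(\delta g)\ge\op{val}(g)$ for all $g$. We write $g_1\equiv g_2$ when $\op{val}(g_1-g_2)>0$. The following result is due to Scanlon \cite{Sc}; see also \cite[Ch.~8]{ADH} and \cite{R}.

\begin{theorem}\label{Scan}
There is a recursively axiomatized first order theory $\mathrm{VDF}$ with the following properties. Its models are contractive fields, and every contractive field embeds in a model. It eliminates quantifiers in the language of differential rings with the relation $\op{val}(g_1)\le\op{val}(g_2)$.
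\end{theorem}

The elimination is effective, since one can enumerate proofs. Describing limits of solutions by differential valuations is a known idea, see \cite{P}. We use it to detect the order of vanishing of a limit.

\begin{proof}[Proof of Theorem \ref{T3}]
Let $d$ be least such that $s,s',\dots,s^{(d)}$ are algebraically dependent over $k$. Compute the irreducible relation $P(s,\dots,s^{(d)})=0$, and put $S=\p P/\p s^{(d)}$. The ring $k[s,\dots,s^{(d)},S^{-1}]$ is closed under differentiation. Any solution $\sigma$ of $P=0$, $S\ne0$ in a differential field containing $k$ defines a differential $k$-homomorphism of this ring, with $s\mapsto\sigma$.

Extend the derivation of $k$ to a derivation $\p$ of $k(t)$ by $\p t=1$. With the $t$-adic valuation and $\delta=t\p$, the field $k(t)$ is contractive. In a model of $\mathrm{VDF}$ containing it we keep the notation $\p=t^{-1}\delta$, and consider the formula
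$$
\varphi(n):\quad\exists\,\sigma\ \bigl(P(\sigma,\dots,\p^d\sigma)=0,\ \ S(\sigma,\dots,\p^d\sigma)\ne0,\ \ t\sigma\equiv n\bigr).
$$
By Theorem \ref{Scan}, its truth for an integer $n$ does not depend on the model.

\smallskip
\emph{Step 1. The truth value of $\varphi(n)$ is constant for $n\ge n_0$, where $n_0$ is computable.}
Eliminate the quantifier, treating $n$ as a free variable. Integers are constants. So on integers $\varphi$ is a Boolean combination of comparisons between valuations of finitely many polynomials in $k(t)[n]$. Write each nonzero one as $t^e(g(n)+O(t))$ with $0\ne g\in k[n]$. Its valuation is $e$ unless $g(n)=0$. Take $n_0\ge1$ larger than all integer roots of these $g$.

\smallskip
\emph{Step 2. If $\dim U=R<\infty$, then $\varphi(n)$ is false for $n\ge R$.}
There is a relation $s_R+c_1s_{R-1}+\dots+c_R=0$ with $c_i\in k$. Let $\sigma$ witness $\varphi(n)$, and let $\sigma_j$ be the image of $s_j$ under $s\mapsto\sigma$. Then
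$$
t^{j+1}\sigma_{j+1}=(\delta+t\sigma-j)(t^j\sigma_j).
$$
Since $\delta$ preserves the maximal ideal, $t^j\sigma_j\equiv n(n-1)\cdots(n-j+1)$. Multiplying the relation by $t^R$ gives $n(n-1)\cdots(n-R+1)=0$.

\smallskip
\emph{Step 3. If $\dim U<\infty$ and $\min_j\nu(s_j)$ is first attained at $j=n$, then $\varphi(n)$ holds.}
The minimum exists because $\dim U<\infty$. Let $\mathcal O$ be the valuation ring of $\nu$, with uniformizer $\pi$, and let $\mathbb F$ be the fraction field of $\mathcal O[[t]]$. For $g=\pi^eg_0\in\mathcal O[[t]]$ with nonzero reduction $\bar g_0$, put
$$
\op{val}(g)=(e,\op{ord}_t\bar g_0)\in\mathbb Z^2,
$$
with the lexicographic order. This defines a valuation on $\mathbb F$. It is contractive for $\delta=t\,d/dt$, where $d/dt$ kills the coefficients.

The Taylor map $T(g)=\sum g^{(j)}t^j/j!$ is a differential embedding of $K$ into $K[[t]]$. Its restriction to $k$, together with $t\mapsto t$, embeds the contractive field $k(t)$ into $\mathbb F$.

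The series $\Phi=\sum s_jt^j/j!$ satisfies $d\Phi/dt=T(s)\Phi$. It has the form $\pi^e\Phi_0$, where $\Phi_0\in\mathcal O[[t]]$ and $\op{ord}_t\bar\Phi_0=n$. Hence $\sigma=T(s)$ lies in $\mathbb F$, and $t\sigma=\delta\Phi_0/\Phi_0\equiv n$. Also $P=0$ and $S\ne0$ at $\sigma$, because $T$ is an embedding. Embedding $\mathbb F$ in a model proves $\varphi(n)$.

\smallskip
Suppose that $\dim U<\infty$. By Steps 1 and 2, $\varphi(n)$ is false for all $n\ge n_0$. So Step 3 gives the first claim.

For the second claim, compute a normal projective model of $K$ over $k$. Let $\Theta$ be the least effective divisor on it that bounds the poles of $s_0,\dots,s_{n_0-1}$. Compute
\begin{equation}\label{beta}
\beta=\dim_kH^0(\Theta).
\end{equation}
If $\dim U<\infty$, then $U\subset H^0(\Theta)$. If some $s_j$ is a linear combination of its predecessors, then so are all later ones. Thus $\dim U<\infty$ exactly when $s_0,\dots,s_\beta$ are linearly dependent over $k$.
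\end{proof}

\section{Finite-dimensionality of Lie algebras of vector fields}\label{S2}

For $0\ne f\in K$, Theorem \ref{T3} with $s=f'/f$ decides whether the derivatives of $f$ span a finite-dimensional $k$-space.

\begin{proof}[Proof of Corollary \ref{C1}]
Take $k=k_0$ with the zero derivation and $K=k_0(w_1,\dots,w_n)$ with the given one. The derivation is locally finite exactly when the derivatives of each $w_i$ span a finite-dimensional space. In that case these spaces can be computed, and it remains to test whether the derivation is nilpotent on them.
\end{proof}

To pass from one vector field to several we use generic controls, as is customary in control theory.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $X_1,\dots,X_r$ be vector fields on a variety $W$, and let $\mathfrak L$ be the Lie algebra they generate over $k_0$. Regard vector fields as functions on $T^*W$, so that their bracket is the Poisson bracket. Let $k=k_0\langle a_1,\dots,a_r\rangle$ with differential indeterminates $a_i$, and let $K=k(T^*W)$. Extend the derivation of $k$ by
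$$
g'=\sum a_i\{X_i,g\},\qquad g\in k_0(T^*W).
$$
The $k$-span $\mathcal U$ of all derivatives of $X_1,\dots,X_r$ lies in $k\otimes\mathfrak L$. We can decide whether $\dim\mathcal U<\infty$. So it suffices to show that in this case $\mathcal U=k\otimes\mathfrak L$.

Fix a basis of $\mathfrak L$, and take a basis $b_\mu$ of $\mathcal U$ in reduced echelon form. Then $b_\mu'=\dot b_\mu+\sum a_i[X_i,b_\mu]$, where the dot differentiates the coordinates. Suppose that the coordinates of the $b_\mu$ are not all in $k_0$, and let $\varrho\ge0$ be their highest order in the $a_i$. The pivot coordinates of $\dot b_\mu$ vanish. Hence the expansion of $b'_\mu$ in our basis has coefficients of order at most $\varrho$. It follows that every $\dot b_\mu$ has order at most $\varrho$, whereas one of them has order $\varrho+1$.

This contradiction shows that $\mathcal U=k\otimes\mathcal U_0$ with $\mathcal U_0\subset\mathfrak L$. From $\sum a_i[X_i,\mathcal U_0]\subset\mathcal U$ we get $[X_i,\mathcal U_0]\subset\mathcal U_0$ for each $i$. Since $\mathcal U_0$ contains the generators, $\mathcal U_0=\mathfrak L$.
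\end{proof}

\section{The factors of a Darboux integrable equation}\label{S3}

From now on all manifolds, maps and groups are local and complex analytic, and we work near generic points. For a rank 2 distribution $(M,\Delta)$ we write $\Delta^i$ for its weak derived flag. We write $M^{(j)}$ for its $j$-th prolongation, which has dimension $\dim M+j$.

\subsection{The quotient representation}

Let $E^{j,l}$ be the manifold with coordinates $x,y,u,p_1,\dots,p_{j+1},q_1,\dots,q_{l+1}$. It carries the characteristic distributions
$$
C_1=\langle D_x,\p_{p_{j+1}}\rangle,\qquad C_2=\langle D_y,\p_{q_{l+1}}\rangle,
$$
where the total derivatives are truncated. Their sum is bracket generating, and $[C_1,C_2]\subset C_1\oplus C_2$. We write $E=E^{0,0}$, $p=p_1$ and $q=q_1$.

The next statement is a form of \cite[Theorem 1.4]{AFV}, which goes back to \cite{V}. We include a short proof of the version we need.

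\begin{prop}\label{quot}
Let \eqref{E} be Darboux integrable. Then there are bracket generating rank 2 distributions $(M_i,\Delta_i)$ of dimensions $n_i\ge3$, $i=1,2$, and a Lie group $G$ acting effectively by symmetries on both, such that
$$
E^{j,l}=\bigl(M_1^{(j)}\times M_2^{(l)}\bigr)/G\qquad(j,l\ge0).
$$
The diagonal action is free, and the quotient map takes the two distributions isomorphically onto $C_1,C_2$. The action on $M_i^{(j)}$ is free for large $j$. The functions $x$ and $y$ come from invariants on $M_1$ and $M_2$ respectively.
\end{prop}

\begin{proof}
Differentiating the integrals, we may assume that both have the same order $l+1$. On $E^{l,l}$ take the frame of $C_1$ dual to $dx,dI$ and the frame of $C_2$ dual to $dy,dJ$. A bracket between the two frames lies in $C_1\oplus C_2$ and kills $x,I,y,J$, so it vanishes. The frames therefore generate commuting Lie algebras $\mathfrak A_1,\mathfrak A_2$. Let $\tilde M_i$ be the leaf of $\mathfrak A_i$ through a generic point $e$.

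On $\tilde M_1\times\tilde M_2\times E^{l,l}$ consider the Lie algebra of fields $(Z_1,Z_2,Z_1+Z_2)$ with $Z_i\in\mathfrak A_i$. Its leaf through $(e,e,e)$ exists by Nagano's theorem \cite{N}. It is the graph of a submersion $\pi:\tilde M_1\times\tilde M_2\to E^{l,l}$.

Let $v\in T_e\tilde M_1\cap T_e\tilde M_2$. An element of $\mathfrak A_2$ with value $v$ commutes with $\mathfrak A_1$, so it is tangent to $\tilde M_1$. Likewise an element of $\mathfrak A_1$ with value $-v$ is tangent to $\tilde M_2$. Together they give a field on the product which commutes with the transitive algebra $\mathfrak A_1\oplus\mathfrak A_2$. It lies in $\ker d\pi$ at $(e,e)$, hence everywhere. A field commuting with a transitive algebra is determined by one value. So these fields form a Lie algebra $\g$, which acts freely on each factor and whose orbits are the fibres of $\pi$.

The distribution $\langle\p_{p_2},\dots,\p_{p_{l+1}}\rangle$ is obtained from the line $C_1\cap\ker dx$ by bracketing $l-1$ times with any $X\in C_1$ such that $Xx=1$. So it lifts to a $\g$-invariant foliation of $\tilde M_1$. Its leaf space $M_1$ is a leaf of $C_1$ in $E^{0,l}$, and $\tilde M_1=M_1^{(l)}$. The same holds for the second factor. Passing to the leaf spaces gives $E=(M_1\times M_2)/G$, and the action is free by a dimension count. Prolongation commutes with this quotient. Finally $n_i\ge3$, since $C_i$ is not integrable on $E$.
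\end{proof}

Put $N=\dim\g$, so that $n_1+n_2=N+5$. Invariants of $G$ on $M_1^{(j)}$ are killed by $D_y$, and there is one independent of $x$ as soon as $n_1+j\ge N+2$. The same applies to $M_2$. Thus
\begin{equation}\label{ord}
\text{there are integrals $I,J$ of orders at most }\max(n_1,n_2)-2 .
\end{equation}
Interchanging $x$ and $y$ if necessary, we assume $n_1\le n_2$. We put
$$
m=n_2-3=N+2-n_1,\qquad\text{so that}\quad N\le2m+1 .
$$

\subsection{Curves of subalgebras}

\begin{lemma}\label{free}
If a subalgebra $\mathfrak a\subset\g$ has orbits of codimension $\rho\ge2$ on $M=M_i^{(j)}$, then it acts freely there.
\end{lemma}

\begin{proof}
The distribution projects to a bracket generating one on the orbit space $\bar M$, so its image has rank 2. Hence $M^{(l)}$ maps invariantly onto $\bar M^{(l)}$, which has dimension $\rho+l$. For large $l$ the action on $M^{(l)}$ is free, so $\dim\mathfrak a\le\dim M-\rho$.
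\end{proof}

\begin{lemma}\label{curve}
Let $\mathfrak a\subset\g$ be a subalgebra with group $A$, and suppose that $\mu=\dim\mathfrak a+2-n_1\ge1$. There is a curve $\zeta(x)$ generating $\mathfrak a$ whose osculating spaces
$$
\h_i(x)=\langle\zeta,\zeta',\dots,\zeta^{(i-1)}\rangle,\qquad i\le\mu,
$$
are proper subalgebras of dimension $i$. Moreover $M_1^{(\mu-1)}=A\times\C$, and the fibres of its projection to $M_1^{(j)}$ are the left cosets of $\exp\h_{\mu-1-j}(x)$. The line $\Delta_1\cap\ker dx$ corresponds to $\h_\mu/\h_{\mu-1}$.
\end{lemma}

\begin{proof}
The manifold $M_1^{(\mu-1)}$ has dimension $\dim\mathfrak a+1$ and carries the invariant $x$. By Lemma \ref{free} the orbits have codimension one, so the action is free. Take an integral curve parametrized by $x$ as a section. The distribution on $A\times\C$ is then $\langle\p_x,\zeta(x)\rangle$ with $\zeta(x)$ left invariant. Since it is bracket generating, the curve generates $\mathfrak a$.

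The field $\zeta$ is proportional to $\p_{p_\mu}$, and $\p_x\equiv D_x$ modulo $\zeta$. Therefore $\h_i$ spans $\langle\p_{p_\mu},\dots,\p_{p_{\mu-i+1}}\rangle$ for $i\le\mu$. These distributions are integrable and have the stated meaning. Finally $\mu<\dim\mathfrak a$, because $n_1\ge3$.
\end{proof}

\subsection{Large Vessiot algebras}

\begin{prop}\label{large}
Let $m\ge500$. Then $\g$ has a nilpotent ideal $\n$ of codimension $\epsilon\le1$ with the following properties.
\begin{enumerate}
\item The algebra $\g$ acts on $V=\n/[\n,\n]$ by scalars, through a character $\chi$ with kernel $\n$.
\item The ideal $\z=[\n,\n]$ has dimension at most one. If $\z\ne0$, every abelian subalgebra of $\n$ has codimension at least $m-1$.
\item For the curve that Lemma \ref{curve} attaches to $\n$, where $\mu=m-\epsilon$, the subalgebra $\h_\mu$ is abelian and injects into $V$.
\end{enumerate}
\end{prop}

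\begin{proof}
In the first two steps $\zeta$ is the curve attached to $\g$.

\smallskip
\emph{Step 1. The algebra $\g$ is solvable.}
First, the isotropy algebra $\h_{m-1}(x)$ is solvable. Indeed, a semisimple subalgebra of it preserves the line $\Delta_1\cap\ker dx$ at the fixed point, so it acts trivially on the plane $\Delta_1$. It then acts trivially on the graded tangent space, which this plane generates, and hence on the tangent space. A semisimple algebra of fields vanishing to second order at a point is zero.

Suppose that $\g$ has a simple quotient $\mathfrak s$. Let $W$ be its standard module if $\mathfrak s$ is classical, and its adjoint module otherwise. Put $e=\dim W$. By Lie's theorem $\h_{m-1}(x)$ has a common eigenvector $v(x)\in W$. Let $W_j=\langle v,\dots,v^{(j-1)}\rangle$. The identity
\begin{equation}\label{Leib}
\zeta^{(i)}v^{(j)}=(\zeta^{(i)}v^{(j-1)})'-\zeta^{(i+1)}v^{(j-1)}
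\end{equation}
shows that $\zeta^{(i)}W_j\subset W_j$ for $i+j\le m-1$.

Assume $m\ge2e+2$. The space $W_e$ is constant and invariant, so $W_e=W$. For $i\le e$, both $\zeta^{(i)}$ and $\zeta^{(i+1)}$ are triangular in the basis $v,\dots,v^{(e-1)}$. By \eqref{Leib} all diagonal entries of $\zeta^{(i)}$ are equal, hence zero. Thus $\zeta^{(i)}v=0$ for $i\le e$, and \eqref{Leib} gives $\zeta W=0$. This is impossible, as the curve generates $\g$.

So $m\le2e+1$ and $\dim\mathfrak s\le N\le4e+3$. A classical algebra has dimension at least $e(e-1)/2$, which forces $e\le9$. For an exceptional algebra $e\le248$. In both cases $m<500$, a contradiction.

\smallskip
\emph{Step 2. The ideal $\n$.}
Suppose first that $\dim\g/[\g,\g]\ge2$. The curve spans this quotient, so $\h_2$ injects into it and $[\zeta,\zeta']=0$. Let $\Pi(x)$ be the spectral projector onto the generalized null space of $\op{ad}\zeta(x)$. It commutes with $\op{ad}\zeta$ and $\op{ad}\zeta'$. Hence $\Pi'$ commutes with $\op{ad}\zeta$, and so with $\Pi$. Differentiating $\Pi^2=\Pi$ now gives $\Pi'=0$. The image of $\Pi$ is thus a constant subalgebra containing the curve, so it is $\g$. The solvable algebra $\g$ is generated by ad-nilpotent elements, and is therefore nilpotent. We take $\n=\g$.

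Otherwise $\n=[\g,\g]$ is nilpotent of codimension one. Rescale $\zeta$ to be constant modulo $\n$. Then $\zeta'\in\n$ and $[\zeta,\zeta']=\lambda(x)\zeta'$. The action of $\zeta$ on $V$ does not depend on $x$, so the image of $\zeta'$ lies in a fixed eigenspace $V_\lambda$. The subalgebra spanned by $\zeta(x_0)$ and the preimage of $V_\lambda$ contains the curve. Hence $V=V_\lambda$. Moreover $\lambda\ne0$, since $[\g,\g]=\n$. This proves (1).

\smallskip
\emph{Step 3. The structure of $\n$.}
Now let $\zeta$ be the curve attached to $\n$, and let $\gamma$ be its image in $V$. We have $\dim\n\le2\mu+2$. A proper subalgebra of a nilpotent algebra does not map onto its abelianization. Since $\gamma$ spans $V$, it follows that $\h_\mu$ injects into $V$. So $\h_\mu$ is abelian, which is (3).

By induction on $a+b$, the Leibniz rule gives $[\zeta^{(a)},\zeta^{(b)}]=0$ for $a+b\le2\mu-2$. Let $\n^i$ be the lower central series. A nonzero functional on $\n^2/\n^3$ defines a nonzero skew form $\omega$ on $V$, and $\omega(\gamma(x_1),\gamma(x_2))$ is divisible by $(x_1-x_2)^{2\mu-1}$.

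Take a generic point as $x=0$, and choose a basis in which the components of $\gamma$ are $x^i+\cdots$, $0\le i<\dim V$. The lowest homogeneous term of $\omega(\gamma(x_1),\gamma(x_2))$ is a nonzero polynomial of degree less than $\dim V$ in each variable. It is divisible by $(x_1-x_2)^{2\mu-1}$. Hence $\dim V\ge2\mu$. If equality holds, this term is a multiple of $(x_1-x_2)^{2\mu-1}$, so $\omega$ is unique up to scale. Applying the inequality to $V/\ker\omega$ gives $\op{rank}\omega\ge2\mu$.

Since $\dim\n\le2\mu+2$, we conclude that $\dim\n^2/\n^3\le1$. If $\n^3\ne0$, the Jacobi identity gives a nonzero $\alpha\in V^*$ with $\alpha\wedge\omega=0$, so that $\op{rank}\omega\le2$. Thus $\n^3=0$. Finally, an $\omega$-isotropic subspace of $V$ has codimension at least $\mu\ge m-1$. This proves (2).
\end{proof}

\section{A bound for the order of integrals}\label{S4}

Until the end of the proof of Theorem \ref{T1} we assume that \eqref{E} is Darboux integrable, with
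\begin{equation}\label{hyp}
n_1\le n_2,\qquad m\ge2^{11}.
\end{equation}
We keep the notation $\mu=m-\epsilon$ and the curve $\gamma(x)\in V$, and put $V_i(x)=\langle\gamma,\dots,\gamma^{(i-1)}\rangle$. Points of $M_i$ are denoted by $z_i$. The ranks $r_i$ of $\Delta_2^i$ satisfy $r_i<2^{i+1}$, and they increase strictly until they reach $n_2$.

\subsection{A Wronskian}

Let $Q=TM_2/\Delta_2^8$, a bundle of rank $\ell=n_2-r_8$. Let $\mathfrak k_j(z_1)$ consist of the elements of $\g$ that vanish on the whole fibre of $M_1^{(j)}\to M_1$ over $z_1$.

\begin{lemma}\label{eval}
(i) We have $\n(z_2)+\Delta_2^2=T_{z_2}M_2$ and $\z(z_2)\subset\Delta_2^8$. So evaluation at $z_2$ induces a surjection $V\to Q_{z_2}$.

(ii) For $1\le j\le\mu-1$, the space $\mathfrak k_j(z_1)$ lies in $\n$ and projects isomorphically onto $V_{\mu-1-j}(x)$.
\end{lemma}

\begin{proof}
(i) Since $n_2\le N+2\le\dim\n+3$, Lemma \ref{free} shows that the space of $\n$-orbits on $M_2$ has dimension at most 3. The image of $\Delta_2^2$ is its whole tangent bundle.

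Let $\z\ne0$. The elements of $\n$ with value in $\Delta_2^4$ at $z_2$ form a subspace of codimension at most $n_2-5=m-2$. By Proposition \ref{large}, two of them, $\xi$ and $\eta$, have a bracket spanning $\z$. Choose sections $v,w$ of $\Delta_2^4$ with the same values at $z_2$. Then
$$
[\xi,\eta]=[v,\eta]+[\xi,w]-[v,w]+[\xi-v,\eta-w].
$$
The last term vanishes at $z_2$, and the others lie in $\Delta_2^8$.

(ii) An element $\xi\in\mathfrak k_1(z_1)$ acts on the plane $\Delta_1$ at $z_1$ as a scalar. The scalar is zero because $\xi x=0$. Choose $\eta\in\n$ whose value spans $\Delta_1\cap\ker dx$. Its image $\bar\eta$ lies in $V_\mu\setminus V_{\mu-1}$. Since $[\xi,\eta]$ vanishes at $z_1$, we have $\chi(\xi)\bar\eta\in V_{\mu-1}$. Hence $\chi(\xi)=0$ and $\xi\in\n$.

By Lemma \ref{curve}, the isotropy algebras of $\n$ along the fibre are $\op{Ad}_g\h_{\mu-1-j}(x)$, where $g$ runs through a coset of $\exp\h_{\mu-1}(x)$. They all coincide, as $\h_{\mu-1}$ is abelian.
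\end{proof}

Let $f(x,z_2)\in Q_{z_2}$ be the image of $\gamma(x)$, and let primes denote $\p_x$ at fixed $z_2$. As $x$ varies, $f$ spans $Q_{z_2}$. So its Wronskian
$$
\tau=f\wedge f'\wedge\dots\wedge f^{(\ell-1)}
$$
is nonzero. This is an analogue of Darboux's determinants for linear equations with a finite Laplace sequence. For $\mathbf i=(i_1<\dots<i_\ell)$ put
$$
w_{\mathbf i}=\frac{f^{(i_1)}\wedge\dots\wedge f^{(i_\ell)}}{\tau},\qquad s=\frac{\tau'}\tau,\qquad s_j=\frac{\tau^{(j)}}\tau .
$$
These functions of $(x,z_2)$ are $G$-invariant, because $G$ acts on $V$ by scalars. So they are functions on $E$, and they do not depend on $p$. On them the prime is the vector field
$$
X=\p_x+p\,\p_u+F\,\p_q ,
$$
and the $s_j$ satisfy \eqref{sj}. Rescaling $\gamma$ adds an arbitrary function of $x$ to $s$.

\subsection{Computing the logarithmic derivative}

Let $K=k_0(x,y,u,p,q)(F)$ and $k=k_0(x)$. Let $\mathcal A=K[p_2,p_3,\dots]$, with fraction field $\mathcal K$. Consider the derivations
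$$
Y_0=\p_y+q\,\p_u+\sum_{j\ge1}D_x^{j-1}(F)\,\p_{p_j},\qquad Y_1=\p_q
$$
of $\mathcal A$. They generate a version of the characteristic Lie ring of \eqref{E}, cf.\ \cite{ZS}, and they satisfy
$$
[D_x,Y_0]=-(Y_0F)\,Y_1,\qquad [D_x,Y_1]=-F_q\,Y_1 .
$$
Let $\B_i$ be the $K$-span of their brackets of length at most $i$, and let $\B=\bigcup\B_i$. Let $\N_j\subset\B$ consist of the derivations that kill $K$ and $p_2,\dots,p_{j+1}$.

By Proposition \ref{quot}, a vector in $T_{z_2}M_2$ defines a vector field along a fibre of $E^{j,0}\to E$. Since the action on $M_1\times M_2$ is free, this field vanishes exactly when the vector is the value of an element of $\mathfrak k_j(z_1)$. Thus, at generic points, $\B$ is identified with $TM_2$, $\B_i$ with $\Delta_2^i$, and $\N_j$ with $\mathfrak k_j$. The operator $[D_x,\cdot\,]$ becomes differentiation along $M_1$.

The image of $\gamma$ spans every quotient of $V$. So, by Lemma \ref{eval} and the nonvanishing of Wronskians, the maps $\N_j\to\B/\B_i$ have maximal rank for $j\ge1$ and $i=8,9$. In particular
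$$
\dim(\N_j\cap\B_9)=\max(0,\,r_9-4-\epsilon-j).
$$
For $j_0=r_8-4-\epsilon\ge4$ we obtain
$$
\B=\B_8\oplus\N_{j_0},\qquad\B_9=\B_8\oplus\N,\qquad\text{where }\N=\N_{j_0}\cap\B_9 .
$$
The dimension formula shows that an element of $\B_9$ is determined by its values on $K$ and on $p_2,\dots,p_{1025}$. It also shows that $j_0$ is the only $j\ge1$ with $\dim(\N_j\cap\B_9)=r_9-r_8$. Hence \emph{the splitting $\B_9=\B_8\oplus\N$ can be computed from $F$}. Extend its projections $\op{pr}_8$ and $\op{pr}_\N$ linearly over $\mathcal K$.

\begin{lemma}\label{trace}
For $Y=Y_0,Y_1$ we have
$$
Ys=-\op{tr}\bigl(\xi\mapsto\op{pr}_\N[\,Y,\op{pr}_8[D_x,\xi]\,]\bigr),
$$
where the trace is taken on $\mathcal K\otimes\N$.
\end{lemma}

\begin{proof}
The map in question is linear over functions, both in $\xi$ and in $Y$. So we may let $Y$ be a section of $\Delta_2$ on $M_2$.

Choose a basis $\theta^\alpha$ of the annihilator of $\Delta_2^8$. Then $\tau=\det\theta^\alpha(\xi_\kappa)$, where the $\xi_\kappa\in\mathfrak k_{j_0}(z_1)$ lift $\gamma,\dots,\gamma^{(\ell-1)}$. Since the $\xi_\kappa$ are symmetries, $\theta^\alpha([Y,\xi_\kappa])=0$. Hence
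$$
Y\log\tau=\sum_\alpha(L_Y\theta^\alpha)(\hat\xi_\alpha),
$$
where $\hat\xi_\alpha$ is the frame of $\N_{j_0}$ dual to $\theta^\alpha$. By duality $[D_x,\hat\xi_\alpha]\in\Delta_2^8$. Differentiating along $M_1$ gives
$$
Ys=\sum_\alpha(L_Y\theta^\alpha)([D_x,\hat\xi_\alpha])=-\sum_\alpha\theta^\alpha\bigl([Y,[D_x,\hat\xi_\alpha]]\bigr).
$$
This is minus the trace of the same map on $\N_{j_0}$. Its image lies in $\N$, so the trace can be computed there.
\end{proof}

The functions $Y_0s$ and $Y_1s$ are defined on $E$ and lie in $\mathcal K$, so they lie in $K$. They determine
\begin{equation}\label{ds}
s_p=0,\quad s_q=Y_1s,\quad s_u=Y_1(Y_0s)-Y_0(Y_1s),\quad s_y=Y_0s-q\,s_u .
\end{equation}

\begin{lemma}\label{rat}
One can rescale $\gamma$ so that $s\in K$. Whenever $s\in K$, all $w_{\mathbf i}$ lie in $K$, and they span a finite-dimensional $k$-space containing all $s_j$.
\end{lemma}

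\begin{proof}
Write $\tau=\sum_{i=1}^R\phi_i(x)\psi_i(z_2)$ with $R$ minimal. Rescale $\gamma$ so that the $\phi_i$ have constant Wronskian. The components of $\mathbf s=(s_0,\dots,s_{R-1})^T$ are linearly independent over functions of $x$, and
$$
X\mathbf s=(\mathsf A(x)-s)\,\mathbf s,\qquad\op{tr}\mathsf A=0 .
$$

Let $\mathcal D$ be the ring of differential operators in $\p_y,\p_u,\p_p,\p_q$ with coefficients in $K$. We have $[X,\mathcal D]\subset\mathcal D$. By \eqref{ds} and induction, the derivatives of each $X^is$ in $y,u,p,q$ lie in $K$. For $Z_1,\dots,Z_R\in\mathcal D$ put
$$
\Omega(Z_1,\dots,Z_R)=\det(Z_1\mathbf s,\dots,Z_R\mathbf s).
$$
This is a polynomial in the $X^is$ with coefficients in $K$. Adding a function of $x$ to $s$ multiplies $\mathbf s$ by a unitriangular matrix depending only on $x$, so it does not change $\Omega$. It also fixes the coefficients of the polynomial, while shifting its arguments arbitrarily. Therefore $\Omega\in K$.

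Choose the $Z_\alpha$ so that $\Omega\ne0$. Then
$$
X\Omega=-Rs\,\Omega+\sum_\alpha\Omega\bigl(Z_1,\dots,[X,Z_\alpha]-[Z_\alpha,s],\dots,Z_R\bigr).
$$
The commutators lie in $\mathcal D$, so $s\in K$.

Now take any scaling with $s\in K$. The space $\N_{\mu-2}$ is one-dimensional. The class $e\in\B/\B_8$ of a generator equals $f/\lambda$ for some function $\lambda$. Write $\nabla=[D_x,\cdot\,]$. Then $\nabla^\ell e=\sum_{i<\ell}c_i\nabla^ie$ with $c_i\in\mathcal K$. From $\tau=\lambda^\ell e\wedge\dots\wedge\nabla^{\ell-1}e$ we get
$$
s=\ell\,D_x\lambda/\lambda+c_{\ell-1}.
$$
So $D_x\lambda/\lambda\in\mathcal K$, and every $f^{(i)}/\lambda$ is defined over $\mathcal K$. Hence $w_{\mathbf i}\in\mathcal K$. Being a function on $E$, it lies in $K$.

As $\dim V<\infty$, the $w_{\mathbf i}$ span a finite-dimensional space over functions of $x$. Elements of $K$ that are linearly dependent over such functions are dependent over the constants of $\p_y,\p_u,\p_p,\p_q$ in $K$, by the Wronskian criterion. These constants form a finite extension of $k$. Finally, each $s_j$ is an integer combination of the $w_{\mathbf i}$.
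\end{proof}

A solution $s\in K$ of \eqref{ds} can be computed. On a normal projective model of $K$ over $k$, a pole of $s$ of order $i$ is a pole of order $i+1$ of its known differential. So $s$ lies in a computable finite-dimensional $k$-space, and it is found by linear algebra. Two solutions differ by a function of $x$. We scale $\gamma$ to match the one we have found.

\subsection{End of the proof}

Apply Theorem \ref{T3} to $s$ and the differential field $(K,X)$. Let $\Theta$ and $\beta$ be as in \eqref{beta}.

\begin{lemma}\label{final}
All $w_{\mathbf i}$ lie in $H^0(\Theta)$, and $n_2<2^{9+\beta}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the valuation of a prime divisor. By Lemma \ref{rat} there is an index $\mathbf i_0$ minimizing $\nu(w_{\mathbf i})$. Express all $f^{(i)}$ in the basis of $Q$ formed by the $f^{(i)}$ with $i\in\mathbf i_0$. The coordinates $g_{\alpha i}$ are zero or of the form $\pm w_{\mathbf i}/w_{\mathbf i_0}$, so they are $\nu$-integral.

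The $\ell$ series $g_\alpha=\sum_ig_{\alpha i}t^i/i!$ have linearly independent reductions. Hence their Wronskian in $t$ has nonzero reduction. This Wronskian equals $w_{\mathbf i_0}^{-1}\sum_js_jt^j/j!$. Therefore
$$
\min_{\mathbf i}\nu(w_{\mathbf i})=\min_j\nu(s_j)=\min_{j<n_0}\nu(s_j),
$$
by Theorem \ref{T3}. This proves the first claim.

For $i\ge8$ let $B_i(z_2)$ be the kernel of the surjection $V\to T_{z_2}M_2/\Delta_2^i$. If $Y$ is a section of $\Delta_2$ and $\xi_\alpha\in\n$, then
$$
[Y,\textstyle\sum c_\alpha\xi_\alpha]\equiv\sum Y(c_\alpha)\xi_\alpha\pmod{\Delta_2}.
$$
By Lemma \ref{eval}(i), it follows that $B_{i+1}$ is spanned by sections of $B_i$ and their derivatives along $\Delta_2$.

Fix a generic $x_0$. In the basis $\gamma^{(i)}(x_0)$ of $V$, the subspace $B_8$ is the graph of a matrix $\mathsf M(z_2)$ with entries $\pm w_{\mathbf i}(x_0,z_2)$. These entries and the constant $1$ span a complex space $\mathcal W$ of dimension at most $\beta$. The quotient $B_{8+l}/B_8$ is spanned by the columns of the derivatives of $\mathsf M$ along $\Delta_2$ of orders $1,\dots,l$.

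At a generic point, the derivatives along $\Delta_2$ of order at most $l$ span a subspace of $\mathcal W^*$. These subspaces increase strictly until they stabilize, so they are stable for $l\ge\beta$. Hence $B_{8+\beta}=B_{9+\beta}$. Since $\Delta_2$ is bracket generating, $\Delta_2^{8+\beta}=TM_2$, and so $n_2<2^{9+\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Given any algebraic $F$, perform the following finite computations.
\begin{enumerate}
\item Find the splitting $\B_9=\B_8\oplus\N$, testing linear relations on $K$ and $p_2,\dots,p_{1025}$.
\item Compute the traces in Lemma \ref{trace}, and solve \eqref{ds} in $K$.
\item Compute $n_0$, $\Theta$ and $\beta$ for this solution.
\end{enumerate}
If a step has no result of the required form, put $\beta=0$. Repeat with $x$ and $y$ interchanged, keep the larger $\beta$, and set
$$
b(F)=\max(2^{12},\,2^{9+\beta}).
$$

Suppose that \eqref{E} is Darboux integrable. If \eqref{hyp} holds in one of the two orientations, then all steps succeed in that orientation, and Lemma \ref{final} gives $\max(n_1,n_2)<b(F)$. Otherwise $\max(n_1,n_2)<2^{12}$. In both cases \eqref{ord} gives integrals of orders at most $b(F)$.

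Finally, an integral $I$ of order at most $b$ exists exactly when the brackets of $C_2$ on $E^{b-1,0}$ span a distribution of generic corank at least two. This is a finite computation, and the same test applies to $J$.
\end{proof}

\section{Examples and families of equations}\label{S5}

{\bf Example 1.} The formula $\varphi$ of Section \ref{S1} detects integers hidden in the coefficients. Let $k=k_0(x)$, $K=k(y)$ with $y'=0$, and $s=c/(x+y)$ with $0\ne c\in k_0$. The relation $P=0$ is $cs'+s^2=0$. If $t\sigma\equiv n$, then $t^2\p\sigma\equiv-n$. So $\varphi(n)$ implies $n(n-c)=0$. Indeed, $(x+y)^c$ satisfies a linear equation over $k$ only when $c$ is a positive integer, and the least order is then $c+1$.

\smallskip
{\bf Example 2.} Consider the linear equations
\begin{equation}\label{fam}
u_{xy}=\Bigl(\sum_{i=1}^n\frac{c_i}{x+y+i}\Bigr)u_x,
\end{equation}
and put $T(\xi)=\prod(\xi+i)^{c_i}$. The function $u_x/T(x+y)$ is always an integral. With $q_0=u$, we have $D_xq_j=p\,T^{(j)}/T$. So the condition $D_xJ=0$ splits into
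$$
J_x=0,\qquad\sum_jT^{(j)}(x+y)\,J_{q_j}=0 .
$$
If an integral $J$ exists, then $T$ satisfies a linear equation with constant coefficients. It is then entire, and all $c_i$ are non-negative integers. Conversely, in that case $q_r$ is an integral for $r=1+\sum c_i$.

\begin{cor}
No algorithm decides whether an algebraic family of equations \eqref{E} contains a Darboux integrable one.
\end{cor}

\begin{proof}
Given $H\in\mathbb Z[c_1,\dots,c_n]$, restrict \eqref{fam} to the complex hypersurface $H=0$. This family has an integrable member exactly when $H$ has a zero in non-negative integers. That question is undecidable \cite{M}.
\end{proof}

\end{document}
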